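\documentclass[12pt, reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\def\D{{\mathbb D}}
\def\C{{\mathbb C}}
\def\LL{{\mathcal L}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{When Gromov hyperbolicity implies finite type in $\C^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a bounded smooth pseudoconvex domain $\{\rho<0\}\subset\C^2$ with $\log\log\|\rho\|_{\mathcal C^N}=o(N)$, for instance one with Gevrey boundary, is Gromov hyperbolic for the Kobayashi distance if and only if it has finite type. The growth condition is sharp: we construct a Gromov hyperbolic domain of infinite type with $\log\log\|\rho\|_{\mathcal C^N}=O(N)$. This disproves a conjecture of Bracci and Gaussier. We also show that the boundary of a Gromov hyperbolic bounded $\mathcal C^2$ domain in $\C^2$ contains no analytic disc.
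\end{abstract}
\maketitle

\section{Introduction}

A basic question about the Kobayashi distance of a bounded domain is how its large scale geometry reflects the $CR$ geometry of the boundary. We call a domain \emph{Gromov hyperbolic} if its Kobayashi distance is complete and Gromov hyperbolic. Such a domain is pseudoconvex.

Strong pseudoconvexity implies Gromov hyperbolicity by a theorem of Balogh and Bonk \cite{BB}. For smooth bounded convex domains, Zimmer \cite{Zim1} showed that Gromov hyperbolicity is equivalent to finite type (see also \cite{GS,NTT}), and Sarkar \cite{Sar} extended this to $\C$-convex domains. With no convexity assumption, Fiacchi \cite{Fia} proved that a bounded smooth pseudoconvex domain of finite type in $\C^2$ is Gromov hyperbolic, and that its Gromov compactification is its Euclidean closure (see also \cite{LPW,Zha}). Edigarian \cite{E1} showed that finite type is no longer sufficient in $\C^3$.

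This paper is about the converse of Fiacchi's theorem, which was conjectured by Bracci and Gaussier \cite[Section 4]{BG}. A weaker question, raised in all dimensions by Arosio, Dall'Ara and Fiacchi \cite{ADF}, is whether an analytic disc in a smooth boundary prevents Gromov hyperbolicity. It does for convex and $\C$-convex domains \cite{GS,Zim2} and for worm domains \cite{ADF}.

Let $\rho$ be a smooth defining function of $\Omega$. The \emph{type} of $\xi\in\partial\Omega$ is the supremum of $\operatorname{ord}(\rho\circ f)/\operatorname{ord}(f-\xi)$ over nonconstant germs of holomorphic curves $f$ through $\xi$. Put $M_N(\rho)=3+\max_{|\alpha|\le N}\sup|\partial^\alpha\rho|$, where the supremum is over a fixed compact neighborhood of $\overline\Omega$. Our main result is the following.

\begin{theorem}\label{main}
Let $\Omega=\{\rho<0\}\subset\C^2$ be a bounded smooth pseudoconvex domain such that
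\begin{equation}\label{reg}
\liminf_{N\to\infty}\frac{\log\log M_N(\rho)}{N}=0 .
\end{equation}
Then $\Omega$ is Gromov hyperbolic if and only if it has finite type.
\end{theorem}

The ``if'' part is Fiacchi's theorem and does not need \eqref{reg}. In every Gevrey class we have $\log\log M_N=O(\log N)$, so \eqref{reg} is a mild condition. It is nevertheless sharp, and the conjecture is false for general smooth domains.

\begin{theorem}\label{example}
There is a bounded smooth pseudoconvex domain $\Omega=\{\rho<0\}\subset\C^2$, with $\log\log M_N(\rho)=O(N)$, such that:
\begin{enumerate}
\item $\partial\Omega$ has infinite type along a circle and is strongly pseudoconvex elsewhere;
\item $\Omega$ is Gromov hyperbolic, and the identity extends to a homeomorphism from its Gromov compactification onto $\overline\Omega$.
\end{enumerate}
\end{theorem}

Theorem \ref{main} comes from an estimate that needs only a $\mathcal C^2$ boundary. Let $K_\Omega$ be the Kobayashi metric, $d_\Omega$ the Kobayashi distance, and $\delta(x)=\dist(x,\partial\Omega)$.

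\begin{theorem}\label{rate}
Let $\Omega\subset\C^2$ be a Gromov hyperbolic bounded domain with $\mathcal C^2$ boundary. Then $\partial\Omega$ contains no nonconstant analytic disc, and there are $c,\varepsilon>0$ such that, near $\partial\Omega$,
$$K_\Omega(x,X)\ge c\,|X|\exp\Bigl(\varepsilon\,\frac{\log(1/\delta(x))}{\log\log(1/\delta(x))}\Bigr).$$
\end{theorem}

This answers the question of \cite{ADF} in $\C^2$; we do not settle it in higher dimension. The estimate is optimal up to the value of $\varepsilon$ (Example \ref{sharp}). Finally, we identify the metric condition that separates Gromov hyperbolicity from finite type when \eqref{reg} is dropped.

\begin{theorem}\label{growth}
Let $\Omega\subset\C^n$, $n\ge2$, be a Gromov hyperbolic bounded smooth domain, let $o\in\Omega$, and let $\nu$ be the inner unit normal at $\xi\in\partial\Omega$. If
$$\liminf_{t\to0^+}\frac{d_\Omega(o,\xi+t\nu)}{\log(1/t)}>0,$$
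then $\xi$ has finite type. In particular, a bounded smooth pseudoconvex domain in $\C^2$ has finite type if and only if it is Gromov hyperbolic and $d_\Omega(o,\cdot)\ge c\log(1/\delta)-C$ for some $c,C>0$.
\end{theorem}

As in \cite{GS,Zim1}, we obstruct hyperbolicity with two long parallel normal segments. Without convexity we have to find a place where normal segments really are long. For Theorem \ref{rate} we do this by gluing discs that almost lie in $\partial\Omega$ into a Riemann surface.

For Theorem \ref{example} we instead make the normal segments short, by digging narrow logarithmic wells into a flat defining function. Shortcuts in the normal direction were produced in $\C^3$, with singular curves, by Forn\ae ss and Lee \cite{FL} and by Edigarian \cite{E2}. We then deduce hyperbolicity from contraction along an inward flow, in the spirit of \cite{BB,WZ}.

\section{Preliminaries}

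We write $\D_r=\{|\zeta|<r\}$ and $\ell(\eta)=\log(1/\eta)$. The positive constants $c,C$ may change from line to line, and $A\asymp B$ means $cB\le A\le CB$.

\subsection{Gromov hyperbolic spaces}
We refer to \cite[Chapter III.H]{BH} for the basic theory, and write $(x|y)_o$ for the Gromov product. The following criterion is \cite[Proposition 3.1]{Bow}, applied to the graph that joins points at distance at most $1$.

\begin{lemma}\label{guess}
Suppose that any two points $x,y$ of a proper geodesic space are joined by a path $\gamma(x,y)$. Assume that $\gamma(x,y)$ has diameter at most $C$ when $d(x,y)\le1$, and that it always lies in the $C$-neighborhood of $\gamma(x,z)\cup\gamma(z,y)$. Then the space is Gromov hyperbolic, and $\gamma(x,y)$ is at uniformly bounded Hausdorff distance from every geodesic joining $x$ to $y$.
\end{lemma}

\begin{lemma}\label{strip}
In a Gromov hyperbolic space, for every $A\geq 1$ there is $R\ge1$ with the following property. Let $\alpha,\beta$ be paths of length at most $AS$ whose corresponding endpoints are at distance at most $D$. If the endpoints of $\alpha$ are at distance at least $S$, and $S$ is large enough in terms of $D$, then $\dist(\alpha,\beta)\le R$.
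\end{lemma}
\begin{proof}
Let $g$ be a geodesic joining the endpoints $a,b$ of $\alpha$. The function $\theta(x)=(x|b)_a$ is $1$-Lipschitz. Fix $M$ large in terms of the hyperbolicity constant and put $m_j=g((j+\frac12)M)$. If $\theta(x)=jM$ and $\theta(y)=(j+1)M$, the triangle inequality gives $(a|x)_{m_j},(b|y)_{m_j}\ge M/2$. Since $(a|b)_{m_j}=0$, hyperbolicity gives $(x|y)_{m_j}\le C$. So every geodesic from $x$ to $y$ passes within $C$ of $m_j$.

For large $S$ there are at least $S/(2M)$ integers $j$ with $D\le jM\le S-D-M$. For each of them, consider the subpath of $\alpha$ between the first times at which $\theta=jM$ and $\theta=(j+1)M$. Fewer than $S/(6M)$ of these subpaths are longer than $6AM$, and the same holds for $\beta$. Hence for some $j$ both subpaths have length at most $6AM$. A path of length $l\ge1$ passes within $C\log l+1$ of each point of a geodesic with the same endpoints \cite[III.H.1.6]{BH}. Thus both paths pass within $C+C\log(6AM)$ of $m_j$.
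\end{proof}

\subsection{The Kobayashi metric}
We drop the subscript $\Omega$ from $K$ and $d$. On a bounded domain, $c|X|\le K(x,X)\le|X|/\delta(x)$, and $d$ is the integrated form of $K$.

\begin{lemma}\label{flow}
Let $\Omega\subset\C^n$ be a bounded domain with $\mathcal C^2$ boundary. Let $\Theta_s$ be the flow of a $\mathcal C^1$ vector field $V$ on $\overline\Omega$ that points strictly inward along $\partial\Omega$. Then, for $0\le s\le1$,
$$\delta(\Theta_sx)\ge cs,\qquad d(\Theta_sx,\Theta_sy)\le C(1+d(x,y)).$$
In particular, each trajectory has length at most $C\log(s''/s')$ on $[s',s'']\subset(0,1]$.
\end{lemma}
\begin{proof}
The first inequality follows from transversality. For the second it suffices to bound the left side when $d(x,y)$ is less than a small constant. By compactness we may assume that $s$ is small and that $x$ is close to some $\xi\in\partial\Omega$. Let $U$ be a ball of small fixed radius about $\xi$. Translation by $sV(\xi)$ maps $\Omega\cap U$ holomorphically into $\Omega\cap\{\delta\ge cs\}$, and there it differs from $\Theta_s$ by at most $cs/2$. By the Cauchy estimates, $K_{\Omega\cap U}\le CK_\Omega$ in the concentric ball of half the radius. Hence $d_{\Omega\cap U}(x,y)\le C$, and the bound follows.
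\end{proof}

We use two cases of Catlin's estimate \cite{Cat} for a bounded smooth pseudoconvex domain $\{\rho<0\}\subset\C^2$. Near a point of finite type, $K(x,X)\ge c|\partial\rho(X)|/|\rho|$. Near a strongly pseudoconvex point,
\begin{equation}\label{spsc}
K(x,X)\asymp|\partial\rho(X)|/|\rho|+|X|/|\rho|^{1/2}.
\end{equation}
We also need Heinz's mean value inequality \cite[Lemma 4.3.2]{MS}.

\begin{lemma}\label{heinz}
Let $g\ge0$ be of class $\mathcal C^2$ on $\D_r$, with $\Delta g\ge-ag^2$ and $\int_{\D_r}g<\pi/(8a)$. Then $g(0)\le\frac{8}{\pi r^2}\int_{\D_r}g$.
\end{lemma}

\section{Flat discs}

In this section and the next, $\Omega\subset\C^2$ is a bounded pseudoconvex domain with $\mathcal C^2$ boundary, and $\rho$ is the signed distance to $\partial\Omega$, negative in $\Omega$. A holomorphic map $f$ into $\C^2$ is \emph{$\eta$-flat} if $\delta\circ f\le\eta$. Define
$$\mu(\eta)=\sup\{|f'(0)|:\ f:\D\to\C^2\text{ is $\eta$-flat}\}.$$
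This function is finite and nondecreasing. Complex tangent lines show that $\mu(\eta)\ge c\sqrt\eta$ for small $\eta$.

\begin{lemma}\label{harnack}
There is $B>0$ such that every holomorphic $f:\D\to\Omega$ with $\eta:=\delta(f(0))\le1/e$ is $C_r\eta\,\ell(\eta)^B$-flat on $\D_r$, for each $r<1$.
\end{lemma}
\begin{proof}
By \cite{DF} there are $\theta>0$ and a plurisuperharmonic function $g\asymp\delta^\theta$ on $\Omega$. Suppose that $|\zeta_0|\le r$ and $A=\delta(f(\zeta_0))\ge\eta$. Since $\Omega$ is bounded, $g\circ f\ge cA^\theta$ on the pseudohyperbolic disc of radius $cA<1/2$ about $\zeta_0$. Comparison with the Green function with pole $\zeta_0$ gives
$$C\eta^\theta\ge g(f(0))\ge c_rA^\theta/\ell(cA)\ge c_rA^\theta/\ell(\eta).$$
Take $B=1/\theta$.
\end{proof}

There is $r_*>0$ such that every $\xi\in\partial\Omega$ is the origin of unitary coordinates $(z,w)$ in which $|d\rho-d\re w|\le1/20$ on the ball $Q_\xi=B(\xi,r_*)$. Thus
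\begin{equation}\label{lin}
|\re(w(x)-w(x'))-(\rho(x)-\rho(x'))|\le|x-x'|/20,\qquad x,x'\in Q_\xi.
\end{equation}

\begin{lemma}\label{compare}
Let $(z,w),(z,\tilde w):\D\to Q_\xi$ be holomorphic maps with the same first component. Suppose that the second map is $\eta$-flat, and that the first is $\eta$-flat or takes values in $\Omega$. Then $v=w-\tilde w$ satisfies $\re v\le2\eta+|v|/20$, and $|v|\le C_r(|v(0)|+\eta)$ on $\D_r$.
\end{lemma}
\begin{proof}
The first inequality follows from \eqref{lin}. It shows that $v$ omits $[3\eta,\infty)$. So $\sqrt{3\eta-v}$ takes values in the right half-plane, and the Schwarz lemma applies.
\end{proof}

\section{Scaling and the limit leaf}

The goal of this section is the following result.

\begin{proposition}\label{decay}
If $\Omega$ is Gromov hyperbolic, there is $\varepsilon>0$ such that $\mu(\eta)\le C\exp(-\varepsilon\,\ell(\eta)/\log\ell(\eta))$ for small $\eta$.
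\end{proposition}

\begin{proof}
It suffices to find $b$ such that $\mu(\eta\,\ell(\eta)^b)\ge2\mu(\eta)$ for all small $\eta$. Indeed, starting from $\eta$, this inequality can be iterated at least $c\,\ell(\eta)/\log\ell(\eta)$ times. Suppose that there is no such $b$. Then there are $\eta_k\to0$ such that, with $\ell_k=\ell(\eta_k)$ and $m_k=\mu(\eta_k)$,
\begin{equation}\label{plateau}
\mu(\eta_k\ell_k^{\,k})\le2m_k.
\end{equation}
Choose $\eta_k$-flat discs $f^0_k$ with $|(f^0_k)'(0)|\ge m_k/2$, and put $p_k=f_k^0(0)$.

Fix a nonprincipal ultrafilter on the indices $k$. Limits, bounds and the word ``eventually'' refer to it. A sequence is \emph{negligible} if it is $O(\eta_k\ell_k^C)$ for some $C$. Since $m_k\ge c\sqrt{\eta_k}$, negligible sequences are $o(m_k)$.

A sequence $h$ of holomorphic maps $h_k:\D\to\C^2$ is \emph{flat} if $(h_k(0)-p_k)/m_k$ is bounded and $\delta\circ h_k$ is negligible uniformly on each compact set. By \eqref{plateau}, the locally uniform limit $\hat h=\lim(h_k-p_k)/m_k$ then exists, and
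\begin{equation}\label{brody}
|\hat h'(\zeta)|\le4/(1-|\zeta|).
\end{equation}
Wherever $h_k$ takes values in $Q_\xi$, dividing \eqref{lin} by $m_k$ shows that the components of $\hat h$ satisfy
\begin{equation}\label{slope}
|\hat w'|\le|\hat z'|/10.
\end{equation}
A \emph{plaque} is a flat sequence $f$ such that $\hat f$ is an injective immersion. A sequence of points $x_k$ \emph{lies on $f$ at $\zeta\in\D$} if $x_k-f_k(\zeta_k)$ is negligible for some $\zeta_k\to\zeta$.

\medskip
\textbf{Claim 1:} \emph{Let $f$ be a plaque and $h$ a flat sequence with $\hat h(a)=\hat f(\zeta)$. There are discs $U\ni a$, $U'\ni\zeta$ and holomorphic maps $\psi_k:U\to U'$, converging to a map $\psi$ with $\psi(a)=\zeta$, with the following property. If some sequence $h_k(a_k)$, $a_k\in U$, lies on $f$ at a point of $U'$, then $h_k-f_k\circ\psi_k$ is negligible on $U$.}

Use the coordinates at the boundary point $\lim f_k(\zeta)$. By \eqref{slope}, on a fixed neighborhood of $\zeta$ the map $f_k$ eventually parametrizes a graph over the $z$-axis of slope at most $1$. Define $\psi_k$ near $a$ by $z\circ f_k\circ\psi_k=z\circ h_k$. Under the hypothesis, the difference of the $w$-components is negligible at $a_k$. Now apply Lemma \ref{compare} on a disc slightly larger than $U$.

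\medskip
\textbf{Claim 2:} \emph{If $h$ is flat and $\hat h$ is not constant, then for every $a\in\D$ the sequence $h_k(a)$ lies on a plaque.}

Use the coordinates at $\lim h_k(a)$ and put $Z_k=(z\circ h_k-z(h_k(a)))/m_k$. By \eqref{slope}, $\lim Z_k$ has a zero of finite order $q$ at $a$. For a small fixed $\varrho$, eventually $Z_k$ is a proper $q$-sheeted map from a neighborhood of $a$ onto $\D_{2\varrho}$, and it is a connected unbranched covering over $\varrho/2<|Z|<2\varrho$.

On this covering write $w\circ h_k$ as a function $w_k(\lambda)$ of $\lambda=\log Z_k$. It has period $2\pi iq$. Let $v_k(\lambda)=w_k(\lambda+2\pi i)-w_k(\lambda)$. Since $\sum_{j=0}^{q-1}v_k(\lambda+2\pi ij)=0$, the function $\im v_k$ vanishes somewhere on the line $\re\lambda=\log\varrho$. At such a point $v_k$ is negligible, by \eqref{lin}. By Lemma \ref{compare} and periodicity it is negligible on the whole line.

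Let $\varphi_k(Z)$ be the average of $w\circ h_k$ over the fibre $Z_k^{-1}(Z)$. This is a holomorphic function. We have shown that $w\circ h_k-\varphi_k\circ Z_k$ is negligible on $\{|Z_k|=\varrho\}$, and so it is negligible inside by the maximum principle. The graphs of $\varphi_k$ over $\D_\varrho$ form the required plaque.

\medskip
Now take the disjoint union of the parameter discs of all plaques. Identify $(f,\zeta)$ with $(g,a)$ if some sequence lies on $f$ at $\zeta$ and on $g$ at $a$. By Claim 1, exactly the same sequences then lie on both, so this is an equivalence relation. Claim 1 also shows that the relation is closed and is locally given by biholomorphisms. Hence the quotient is a Hausdorff complex manifold of dimension one.

Let $\LL$ be the component determined by $f^0$ near $0$. The maps $\hat f$ define a holomorphic immersion $\iota:\LL\to\C^2$, so $\LL$ is not compact. We say that a sequence lying on $f$ at $\zeta$ lies \emph{over} the class of $(f,\zeta)$.

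By Claims 1 and 2, every flat sequence $h$ with $h_k(0)$ over a point of $\LL$ has a holomorphic \emph{lift} $\Psi:\D\to\LL$, such that $h_k(a_k)$ lies over $\Psi(a)$ whenever $a_k\to a\in\D$. (If $\hat h$ is constant, Claim 1 and connectedness give a constant lift.)

\medskip
\textbf{Claim 3:} \emph{There is a complete conformal metric on $\LL$ for which every lift has derivative of norm at most $1$ on $\D_{1/2}$.}

Take a closed disc $E_0\subset\LL$ and a compact neighborhood $E_1$ of it. Choose a conformal metric on $\LL$ that agrees outside $E_1$ with the Poincar\'e metric of $\LL\setminus E_0$. It is complete. Let $|\zeta|<1/2$. If $\Psi(\zeta)\in E_1$, the derivative is bounded by \eqref{brody}, since $\iota\circ\Psi=\hat h$. Otherwise \eqref{brody} shows that $\Psi$ avoids $E_0$ on a disc of fixed radius about $\zeta$, and the Schwarz lemma bounds the derivative. It remains to rescale the metric.

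\medskip
Given a compact set $E\subset\LL$, cover it by finitely many \emph{charts}, that is, relatively compact subdiscs of plaques. Let $\Sigma_k\subset\C^2$ be the union of the images of their closures, and put $H_k=\dist(\cdot,\Sigma_k)$. By Claim 1 and compactness, one negligible sequence $\eta_k'>0$ bounds both $\delta$ on $\Sigma_k$ and all the errors in the identifications between these closed charts.

\medskip
\textbf{Claim 4:} \emph{There is $A\ge1$, independent of $E$ and of the charts, with the following property. Let $\gamma_k:[0,T]\to\Omega$ have Kobayashi speed at most $1$. Suppose that $\gamma_k(0)$ lies over $y_0$, that $E$ contains the ball of radius $T+1$ about $y_0$, and that $H_k(\gamma_k(0))/\eta_k'\to\infty$. Then $\gamma_k(T)$ lies over a point within distance $T$ of $y_0$, and eventually}
$$|\log H_k(\gamma_k(T))-\log H_k(\gamma_k(0))|\le A(T+1).$$

Choose $c_0<1/4$, depending only on $\Omega$, so that points at Kobayashi distance at most $2c_0$ are at Euclidean distance less than $r_*/4$. By subdivision it suffices to treat $T\le c_0$ and to bound the left side by $7$. Then the paths stay in $\frac14Q_\xi$, where $\xi=\lim\gamma_k(0)$.

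In $Q_\xi$ each chart is locally a graph $w=\varphi_k(z)$ of slope at most $1$. Put $v=w-\varphi_k(z)$. Along a sequence lying over $E$, the values of $v$ given by different charts differ by $O(\eta_k')$, and
$$H_k-O(\eta'_k)\le|v|\le2H_k+O(\eta_k').$$

Let $x_k\in\Omega\cap\frac12Q_\xi$ lie over a point within distance $T+\frac12$ of $y_0$, with $|v(x_k)|/\eta_k'\to\infty$. Let $h_k:\D\to\Omega$ be any discs with $h_k(0)=x_k$. By Lemma \ref{harnack} they form a flat sequence, and by Claim 3 its lift maps $\D_{c_0}$ into $E$. The functions $v\circ h_k/|v(x_k)|$ are holomorphic near each point of $\D_{c_0}$, and they are independent of the chart up to $o(1)$. By Lemma \ref{compare} they converge to a holomorphic function $F$ on $\D_{c_0}$ with $|F(0)|=1$ and $\re F\le|F|/20$. So $F$ omits $[0,\infty)$, and $|F'(0)|\le4/c_0$.

Let $\zeta$ be the chart coordinate, viewed as a function of $z$. For vectors with $K(x_k,X_k)\le1$, we conclude that eventually
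\begin{equation}\label{speeds}
|dv(X_k)|\le\frac5{c_0}|v(x_k)|,\qquad \|d\zeta(X_k)\|_{\LL}\le1+o(1),
\end{equation}
where the second inequality comes from Claim 3.

Since the points and vectors were arbitrary, \eqref{speeds} holds uniformly when $\zeta$ ranges over a small disc of a chart and $|v|/H_k(\gamma_k(0))$ over a fixed compact subinterval of $(0,\infty)$. Integrating up to the first exit time, we see that $\gamma_k$ follows a suitable chart for a time bounded below independently of $k$. So we can integrate \eqref{speeds} over $[0,T]$ with boundedly many changes of chart. Each change alters $v$ by $O(\eta_k')=o(|v|)$. Thus $\log|v|$ changes by at most $5+o(1)$, and the claim follows.

\medskip
We can now reach a contradiction. Let $R$ be given by Lemma \ref{strip} for the constant $4A$. Since $\LL$ is complete and not compact, it has points $y_0,y_1$ at distance greater than $R+1$. Join them by a chain of small charts. Let $S$ be large. Take $E$ containing the chain and the ball of radius $S+R+2$ about $y_0$, and include the chain among its charts. Choose $x_k^i$ over $y_i$ in the end charts of the chain. With $\nu=-\nabla\rho$ and $t_k=\eta_k'\ell_k$, put
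$$\alpha_k^i(s)=x_k^i+e^st_k\,\nu(x_k^i),\qquad 0\le s\le S,\quad i=0,1.$$
These paths lie over $y_i$, and along them both $\delta$ and $H_k$ equal $(1+o(1))e^st_k$. Hence they have length at most $2S$. By Claim 4, eventually the endpoints of $\alpha^0_k$ are at distance at least $S/(2A)$, and $\dist(\alpha_k^0,\alpha_k^1)>R$.

On the other hand, $d(\alpha_k^0(s),\alpha_k^1(s))\le D$, where $D$ depends only on the chain. To see this, put $t=e^st_k$. If $U'\ni\zeta$ is a small chart of a plaque $f$, then $f_k(U')+t\nu(f_k(\zeta))\subset\Omega$. Changing the normal vector within the chart, or passing to the next chart, moves a point by at most $t/4$ at depth at least $t/2$. So each link of the chain costs a bounded distance. For large $S$ this contradicts Lemma \ref{strip}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rate}]
A nonconstant disc in $\partial\Omega$ would give $\inf\mu>0$, contrary to Proposition \ref{decay}. If $f:\D\to\Omega$ is holomorphic and $\eta=\delta(f(0))$ is small, then $|f'(0)|\le2\mu(C\eta\,\ell(\eta)^B)$ by Lemma \ref{harnack}. Proposition \ref{decay} now gives the estimate.
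\end{proof}

\section{Sufficiently regular Gromov hyperbolic domains have finite type}

\begin{proof}[Proof of Theorem \ref{main}]
Finite type implies Gromov hyperbolicity by \cite{Fia}. Conversely, suppose that $\Omega$ is Gromov hyperbolic and has a point of infinite type. Take unitary coordinates centered there, with $d\rho(0)$ a positive multiple of $d\re w$.

Fix a large $N$ and put $M=M_{N+1}(\rho)$. The constants below do not depend on $N$. Let $\rho_N(z,w,\bar z,\bar w)$ be the Taylor polynomial of $\rho$ of degree $N$. Then $|\rho-\rho_N|\le CM|x|^{N+1}$ near $0$. As a polynomial in four independent complex variables $x$, the nonlinear part of $\rho_N$ is bounded by $CM|x|^2$ for $|x|\le1$. By Rouch\'e's theorem, the equation $\rho_N(z,w,0,0)=0$ has a holomorphic solution $w=\varphi(z)$ on $|z|<c/M$, with $|\varphi(z)|\le|z|$.

In $\C^2$ the type can be computed with nonsingular curves \cite[Chapter 4]{DA}. So there is a holomorphic germ $\psi$ with $\psi(0)=0$ and $\rho(z,\psi(z))=O(|z|^{N+1})$. The pure powers of $z$ in this relation give $\rho_N(z,\psi(z),0,0)=O(z^{N+1})$, whence $\varphi-\psi=O(z^{N+1})$. Therefore the holomorphic function
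$$(z,z')\mapsto\rho_N\bigl(z,\varphi(z),z',\overline{\varphi(\bar z')}\bigr)$$
vanishes to order at least $N+1$ at $0$. It is bounded by $C$ on the bidisc of radius $c/M$. The Schwarz lemma gives
$$\delta(z,\varphi(z))\le(C_1M|z|)^{N+1},\qquad|z|<c/M,$$
for a large constant $C_1$.

Put $r=(C_1M)^{-2}$ and $t=\log(1/r)$. The graph of $\varphi$ over $\D_r$ is $r^{N/2}$-flat, so Proposition \ref{decay} yields
$$e^{-t}\le\mu(r^{N/2})\le C\exp\Bigl(-\frac{\varepsilon Nt}{2\log(Nt)}\Bigr).$$
Hence $\log(Nt)\ge cN$. Thus $\log\log M_{N+1}(\rho)\ge cN$ for all large $N$, which contradicts \eqref{reg}.
\end{proof}

\section{A domain of infinite type}

\subsection{The potential}
For small $z\ne0$ put
$$t=t(z)=\log\frac1{|z|},\qquad\omega(t)=t^{-t},\qquad p(z)=\omega(t),\qquad r(z)=\frac{|z|}{1+\log t},$$
and let $p(0)=0$. We work in $|z|<2r_0$, where $r_0$ is sufficiently small. The constants in this section do not depend on $r_0$. Direct computation gives
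$$\omega(t-a)\asymp t^a\omega(t)\quad(|a|\le5),\qquad p_{z\bar z}\asymp p/r^2 .$$
On the disc $D(z,4r(z))$, the functions $p$ and $r$ are comparable to their values at the center. The Cauchy estimates in $(z,\bar z)$ give $|\nabla^Np|\le C^{N+1}N!\,p\,r^{-N}$.

We now define the profile of a well. For large $L$ put $\lambda=e^{-L}$ and, for $0\le x\le1$,
$$T=-\tfrac12\log(x+\lambda^2),\qquad B(x)=\frac1{x+\lambda^2}\Bigl(\frac1{(1+T)^2}+\frac1{(1+L-T)^2}\Bigr).$$
Note that $B\ge c$. Let $\sigma_L(\xi)=F(|\xi|^2)$, where $xF'(x)=\int_0^xB$ and $F(1)=0$. Then $(\sigma_L)_{\xi\bar\xi}=B(|\xi|^2)$. Using $T$ as the variable of integration, we find $xF'\asymp1$ for $x\ge\lambda^2$. Also $0\le F'\le C\lambda^{-2}$ everywhere. Hence $\sigma_L\le0$ increases with $|\xi|$, and
\begin{equation}\label{profile}
-\sigma_L(0)\asymp L,\qquad\sigma_L(2\xi)\le\sigma_L(\xi)+C\quad(|\xi|\le1/2).
\end{equation}
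On $1/8\le|\xi|\le1$, the function $\sigma_L$ and each of its derivatives are bounded independently of $L$. Moreover $B$, and with it $F'(x)=\int_0^1B(sx)\,ds$, is holomorphic and $O(\lambda^{-2})$ within distance $\lambda^2/10$ of $[0,1]$. Therefore $|\nabla^N\sigma_L|\le C^{N+1}N!\,L\lambda^{-2N}$.

Let $Y\subset\{0<|y|<r_0\}$ be a maximal set for which the discs $D(y,r(y))$ are pairwise disjoint. Every $z$ with $0<|z|<r_0$ is within $3r(z)$ of $Y$. Near $y\in Y$ we use the coordinate $\xi=(z-y)/r(y)$, and we put $\Delta_y=\{|\xi|<1/2\}$. Fix a cutoff $0\le\chi_0\le1$ of Gevrey class $2$, equal to $1$ for $|\xi|\le1/2$ and to $0$ for $|\xi|\ge3/4$. For a small absolute constant $\epsilon>0$ define
$$P(z)=p(z)+\epsilon\sum_{y\in Y}p(y)\,(\chi_0\sigma_{t(y)})\Bigl(\frac{z-y}{r(y)}\Bigr).$$

\begin{lemma}\label{potential}
The function $P$ has the following properties on $|z|<r_0$.
\begin{enumerate}
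\item It is smooth, it vanishes to infinite order at $0$, and $\|P\|_{\mathcal C^N}\le\exp(e^{CN})$ for $N\geq1$.
\item $P-p/2$ is subharmonic and $-C\omega(t-1)\le P\le p$. Moreover $-P(y)\asymp\omega(t(y)-1)$ for $y\in Y$, while $P\ge-Cp$ outside the discs $\Delta_y$.
\item $\Delta\log P_{z\bar z}\ge-CP_{z\bar z}/p$ for $z\ne0$.
\item For each $z_0\neq0$ there is a holomorphic $\phi:\D\to D(z_0,r(z_0))$ with $\phi(0)=z_0$ such that $\Delta(P\circ\phi)\le Cp(z_0)$ on $\D$ and $\Delta(P\circ\phi)(0)\ge cp(z_0)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The estimates above give $|\nabla^NP|\le C^{N+1}N!^2\,t^{-t}e^{4(N+1)t}$. This decays faster than every power of $|z|$, and $\sup_tt^{-t}e^{4(N+1)t}=\exp(e^{4N+3})$.

(2) Each summand is subharmonic on $\Delta_y$, and its Laplacian is $O(\epsilon p/r^2)$ elsewhere. This gives the first assertion. The others follow from \eqref{profile}.

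(3) Where $|\xi|\ge1/8$ for all $y$, we have $P_{z\bar z}\asymp p/r^2$ and $|\nabla^jP_{z\bar z}|\le Cp/r^{2+j}$ for $j\le2$. This suffices there. On $\Delta_y$,
$$P_{z\bar z}=p_{z\bar z}+g_1+g_2\asymp p(y)r(y)^{-2}B,$$
where $g_1,g_2$ come from the two terms of $B$. For a sum of positive functions, $\Delta\log$ of the sum is at least the minimum of $\Delta\log$ of the terms. The term $p_{z\bar z}$ is handled as before. Each $\log g_i$ is a convex function of $T$ with bounded derivative, and
$$|\Delta_\xi T|=2e^{2T}e^{-2(L-T)}\le CB .$$
So $\Delta\log g_i\ge-CB/r(y)^2\ge-CP_{z\bar z}/p$.

(4) If $|\xi(z_0)|\ge1/4$ for all $y$, take $\phi(\zeta)=z_0+cr(z_0)\zeta$. Otherwise let $\xi_0=\xi(z_0)$ be the coordinate in the relevant disc $\Delta_y$. If $|\xi_0|\le\lambda$, take $\xi=\xi_0+\lambda\zeta$, and note that $B\asymp\lambda^{-2}$ on the image.

If $\lambda<|\xi_0|<1/4$, let $m$ be the value of $\min(1+T,1+L-T)$ at $\xi_0$, and take $\xi=\xi_0e^{m\zeta/4}$. Since $m\le1+\log(1/|\xi_0|)$, the image lies in $\Delta_y$. As $T$ is a $1$-Lipschitz function of $\log|\xi|$, we have $|\xi|^2B\le Cm^{-2}$ on the image. At $\xi_0$ we have $|\xi|^2B\ge m^{-2}/2$.
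\end{proof}

\subsection{The domain and its Kobayashi metric}
Let $\chi(z)$ be a convex nondecreasing Gevrey function of $|z|^2$ that vanishes exactly for $|z|\le r_0/2$ and exceeds $1$ for $|z|\ge3r_0/4$. Define
$$\rho=|w|^2e^{P(z)}+\chi(z)-1,\qquad\Omega=\{(z,w):|z|<r_0,\ \rho<0\}.$$
This is a bounded smooth domain, and $\log\log M_N(\rho)=O(N)$ by Lemma \ref{potential}(1). The complex Hessian of $\rho$ is
$$e^P\bigl(|dw+wP_z\,dz|^2+|w|^2P_{z\bar z}|dz|^2\bigr)+\chi_{z\bar z}|dz|^2 .$$
So $\rho$ is plurisubharmonic, and $\partial\Omega$ is strongly pseudoconvex where $z\ne0$. On the circle $\{z=0,|w|=1\}$ the type is infinite, because $P$ is flat at $0$. This proves Theorem \ref{example}(1).

Put $u=-\log(1+\rho)$. For $w\neq0$ we use the local coordinate $W=-2\log w$, and we write points as $(z,W)$. The function $\re W-P(z)$ is positive on $\Omega$. For $|z|\le r_0/2$ it equals $u$, and there $\Omega$ is given by $\re W>P(z)$. Set $r_1=r_0/4$.

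\begin{lemma}\label{discs}
Let $f=(z,w):\D\to\Omega$ be holomorphic, with $|z(0)|\le r_1$ and $u_0=u(f(0))\le1$. Then $w$ has no zero in $\D_{1/2}$, and
$$\int_\D\log\frac1{|\zeta|}\,P_{z\bar z}(z)|z'|^2\le Cu_0 .$$
If $\psi\ge0$ and both $\psi$ and $P-\psi$ are subharmonic, then $\psi\circ z\le3(\psi(z(0))+u_0)$ on $\D_{1/2}$.
\end{lemma}
\begin{proof}
The first two assertions follow from the Riesz formula for the positive superharmonic function $U=-\log|w|^2-P\circ z$. The function $U+\psi\circ z$ is also superharmonic. So the circle means of $\psi\circ z$ are at most $u_0+\psi(z(0))$, and the Poisson formula gives the last assertion.
\end{proof}

\begin{lemma}\label{layer}
If $|z|\le r_1$ and $0<u\le3p(z)$, then
$$K(x,X)\asymp\frac{|\partial u(X)|}{u}+\Bigl(\frac{P_{z\bar z}}{u}\Bigr)^{1/2}|dz(X)| .$$
\end{lemma}
\begin{proof}
Write $x=(z_0,W_0)$ and $u_0=u(x)$.

\emph{Lower bound.} Let $f$ be a disc centered at $x$. By Lemma \ref{discs} with $\psi=p/2$, we have $p\circ z\le Cp(z_0)$ on $\D_{1/2}$. Hence $|z|\le|z_0|+Cr(z_0)$ there. By the Schwarz--Pick lemma, $|z-z_0|\le r(z_0)$ on some $\D_c$.

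On that disc, $g=P_{z\bar z}(z)|z'|^2$ satisfies $\Delta g\ge-Cg^2/p(z_0)$, by Lemma \ref{potential}(3). Also $\int_{\D_\varrho}g\le Cu_0/\log(1/\varrho)$. For a small fixed $\varrho$, Lemma \ref{heinz} therefore gives $g\le Cu_0$ on $\D_{\varrho/2}$. So the positive function $u\circ f$ has Laplacian $O(u_0)$ there, and hence $|\nabla(u\circ f)(0)|\le Cu_0$. These two bounds prove the lower estimate.

\emph{Upper bound.} Take $\phi$ from Lemma \ref{potential}(4) and put $\phi_1(\zeta)=\phi(c\sqrt{u_0/p(z_0)}\,\zeta)$, with $c$ small. Write $P\circ\phi_1=\re\Phi+G$, with $\Phi$ holomorphic and $G$ a Green potential. Then $|G|\le u_0/4$ and $|\nabla G(0)|\le u_0$. For $|\alpha|,|\beta|\le1$ the disc
$$\zeta\mapsto\bigl(\phi_1(\alpha\zeta),\ W_0+\Phi(\alpha\zeta)-\Phi(0)+\beta u_0\zeta/4\bigr)$$
lies in $\Omega$. Its tangent vector $X$ at $0$ satisfies $P_{z\bar z}|dz(X)|^2\asymp|\alpha|^2u_0$ and $\partial u(X)=\beta u_0/8-\alpha G_\zeta(0)$. Every vector for which the right side in the lemma is less than a small constant arises in this way.
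\end{proof}

\section{The infinite type domain is Gromov hyperbolic}

We keep the domain of Section 6. Constants obtained by compactness may now depend on $r_0$.

The function $u$ has no critical points where it is finite. So we can choose a smooth vector field $V$ on $\overline\Omega$, with $Vu\ge0$ and with $Vu=1$ on $\{u\le2\}$, whose flow is $\Theta_s(z,W)=(z,W+s)$ for $|z|\le r_0/3$. The function $b=p(\min(|z|,r_1))$ is invariant under the flow. We claim that
\begin{equation}\label{contract}
K(\Theta_sx,d\Theta_sX)\le C\Bigl(\frac{u}{u+s}\Bigr)^{1/2}K(x,X)\qquad\text{if }u+s\le3b .
\end{equation}
For $|z|\le r_1$ this follows from Lemma \ref{layer}, since the flow preserves $z$ and $\partial u$. For $|z|\ge r_1$ it follows from \eqref{spsc}, since $\Theta_s^*\partial u=\partial u+O(s)$.

We next define a height function, as a sum of three terms.

\emph{The first term.} Let $t_1=\log(1/r_1)$. Let $\tau(x)$ be the largest $\tau\ge t_1$ such that $|z|\le e^{-\tau}$ and $\re W\le\omega(\tau-3)$. If there is none, put $\tau(x)=t_1$.

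\emph{The second term.} Let $y\in Y$ with $|y|\le r_1/2$. On $\Delta_y$ put $\psi_y=\epsilon p(y)(\sigma_{t(y)}(\xi)-\sigma_{t(y)}(0))$. Extend $\psi_y$ to a $\mathcal C^1$ function that is radial about $y$ and harmonic outside $\Delta_y$. Then $\psi_y\ge0$ and $P-\psi_y$ are subharmonic, and $\psi_y\ge c\,\omega(t(y)-1)$ for $|\xi|\ge1/4$.

Fix a large constant $C_0$. The \emph{foot} of a point $x=(z,W)$ with $z\in\Delta_y$ is $(y,W+C_0p(y))$. Let $\Lambda(x)$ be the value of $u$ at the foot, so that
$$\Lambda=\re W-P(y)+C_0p(y)\ge u+\psi_y+p(y).$$
For a small constant $c_1$, put $q_1=\log^+(c_1\omega(t(y)-1)/\Lambda)$ over these discs $\Delta_y$, and $q_1=0$ elsewhere. Note that $q_1=0$ for $|\xi|\ge1/4$.

\emph{The third term} is $q_2=\log^+(b/u)$. The height is
$$h=(\tau-t_1)+q_1+q_2 .$$
Each term is nonnegative, locally Lipschitz and nonincreasing along the flow, and $h\circ\Theta_1=0$. Moreover $h$ is proper: $\tau\to\infty$ at boundary points with $z=0$, and $q_2\to\infty$ at all others.

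\begin{lemma}\label{H1}
The functions $\tau,q_1,q_2$ are Lipschitz for $d$. In particular $d$ is complete. Moreover:
\begin{enumerate}
\item $|dW|\le C\omega(\tau-3)K$ where $\tau>t_1$;
\item $|dW|\le C\Lambda K$ where $q_1>0$;
\item $|d\log u|\le CK$ and $|d\log b|\le C(u/b)^{1/2}K$ where $q_2>0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $f$ be a disc centered at $x$.

(1) Put $\tau=\tau(x)$. By Lemma \ref{potential}(2), $u(x)\le2\omega(\tau-3)$. Lemma \ref{discs} gives $p\circ z\le15\,\omega(\tau-3)\le\omega(\tau-4)$ on $\D_{1/2}$, so $|z|\le e^{4-\tau}$ there. Hence $|z'(0)|\le Ce^{-\tau}$, and $|z|\le e^{1-\tau}$ on some $\D_c$. On that disc $\re W>P\ge-\omega(\tau-3)$, which gives $|W'(0)|\le C\omega(\tau-3)$. These two bounds give $|d\tau|\le CK$, whichever of the two constraints defining $\tau$ is active.

(2) Lemma \ref{discs} gives $\psi_y\circ z\le3\Lambda(x)\le3c_1\omega(t(y)-1)$ on $\D_{1/2}$. As $c_1$ is small, $z(\D_{1/2})\subset\Delta_y$. So $\Lambda\circ f$ is positive and harmonic on $\D_{1/2}$, and $|W'(0)|\le4\Lambda(x)$. In particular $|dq_1|\le CK$.

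(3) Use Lemma \ref{layer}, \eqref{spsc} and $P_{z\bar z}\ge cp/r^2$. In particular $|dq_2|\le CK$.
\end{proof}

The next lemma is where the wells shorten the normal segments.

\begin{lemma}\label{H2}
For $0\le s\le1$ we have $d(x,\Theta_sx)\le C(h(x)-h(\Theta_sx))+C$.
\end{lemma}
\begin{proof}
We write $x\sim x'$ if $d(x,x')$ is bounded by a uniform constant.

\textbf{Claim 1:} \emph{If $z\in\Delta_y$ and $u\ge p(z)$, then $x=(z,W)$ is at bounded distance from its foot.}

In the half-plane over $z$ we have $x\sim(z,W+C_0p(y))$. By \eqref{profile}, $P\le P(z)+C_0p(y)$ on $D(y,2|z-y|)$, provided $C_0$ is large. So the horizontal disc $D(y,2|z-y|)\times\{W+C_0p(y)\}$ lies in $\Omega$.

Now fix $\theta=\im W$, and let $a(\tau)=(0,\omega(\tau-3)+i\theta)$.

\textbf{Claim 2:} \emph{Let $t=t(z)\ge t_1+5$, and let $y\in Y$ with $|y-z|\le3r(z)$. If $\im W'=\theta$ and $u(y,W')\asymp\omega(t-1)$, then $(y,W')\sim a(\tau)$ for all $\tau\in[t+2,t+\frac52]$.}

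Write $a(\tau)=(0,W'')$, so that $\omega(t-\frac12)\le\re W''\le\omega(t-1)$. Since $P\le p$, the disc $D(0,e^{1/2-t})\times\{W''\}$ lies in $\Omega$. Hence $a(\tau)\sim(y,W'')$. Since $-P(y)\asymp\omega(t-1)$, we have $u(y,W'')\asymp\omega(t-1)$. So $(y,W'')\sim(y,W')$ in the half-plane over $y$.

Claim 2, together with compactness for bounded $\tau$, yields
\begin{equation}\label{axis}
d(a(\tau),a(\tau'))\le C|\tau-\tau'|+C,\qquad\tau,\tau'\ge t_1 .
\end{equation}

\textbf{Claim 3:} \emph{If $q_1(x)=q_2(x)=0$, then $x\sim a(\tau(x))$.}

Since $h$ is proper, we may assume $\tau=\tau(x)\ge t_1+5$. If $\re W\ge\omega(\tau-\frac12)$, the horizontal disc of radius $e^{1/2-\tau}$ gives $x\sim(0,W)$. Here $(0,W)=a(\tau')$ with $\tau\le\tau'\le\tau+\frac52$, and \eqref{axis} applies.

Otherwise $\tau=t(z)=t$. By Claim 2 and \eqref{axis}, it suffices to find a point $(y,W')\sim x$ as in Claim 2. If $z$ lies in some $\Delta_y$, take the foot of $x$. It qualifies because $q_1=0$ and $\re W\le\omega(t-\frac12)$ give $\Lambda\asymp\omega(t-1)$.

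If $z$ lies in no $\Delta_y$, then $\re W\ge-Cp(z)$. For a large constant $C'$ and $W'=W+C'p(z)$, the disc $D(z,4r(z))\times\{W'\}$ therefore lies in $\Omega$. Since $u\ge p(z)$, we get $x\sim(z,W')\sim(y,W')$ for any $y\in Y$ within $3r(z)$ of $z$. Finally $0\le\re W'\le C\omega(t-1)$, so $u(y,W')\asymp\omega(t-1)$.

To finish, split the trajectory into at most three consecutive arcs. On the first, $q_2>0$, and the length is at most $C$ times the decrease of $q_2$, because $K(\cdot,V)\le C/u$. On the second, $q_2=0$ and $q_1>0$. By Claim 1, its endpoints are at distance at most $C$ plus the decrease of $q_1$. On the third, $q_1=q_2=0$. If $|z|\ge r_1$, this arc lies in the compact set $\{h=0\}$. Otherwise we use Claim 3 and \eqref{axis}.
\end{proof}

\begin{lemma}\label{H3}
There is $C_*>0$ such that for every $R$ there is $N(R)$ with the following property. If $d(x,x')\le R$, $0\le s\le1$ and $h(\Theta_sx)\le h(x)-N(R)$, then $d(\Theta_sx,\Theta_sx')\le C_*$.
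\end{lemma}
\begin{proof}
Take $N(R)=3m$, with $m$ large in terms of $R$. One of the three terms of $h$ decreases by at least $m$ along the trajectory of $x$. Let $s'\le s$ be the first time at which that term has decreased by $m$. By Lemma \ref{flow}, it suffices to bound $d(\Theta_{s'}x,\Theta_{s'}x')$ independently of $R$. Let $\gamma$ be a geodesic from $x$ to $x'$. We apply Lemma \ref{H1} along $\gamma$, using a continuous branch of $W$ in Cases 2 and 3.

\textbf{Case 1: the term is $q_2$.} Then $s'=(e^m-1)u(x)\le b(x)$. On $\gamma$ we have $q_2\ge m-CR$ and $u\le e^{CR}u(x)$. For large $m$, Lemma \ref{H1}(3) also gives $b\ge b(x)/2$ on $\gamma$, so $u+s'\le3b$. By \eqref{contract}, the length of $\Theta_{s'}\gamma$ is at most $C_Re^{-m/2}\le1$.

\textbf{Case 2: the term is $q_1$.} Then $s'=(e^m-1)\Lambda(x)$. On $\gamma$ we have $q_1>0$, so $\gamma$ stays over one disc $\Delta_y$, and
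$$|W(x')-W(x)|\le C_R\Lambda(x)\le s'/2.$$
The feet of $\Theta_{s'}x$ and $\Theta_{s'}x'$ have $u\ge s'$, and their $W$-coordinates differ by at most $s'/2$. So they are at uniformly bounded distance. Since $s'\ge p$ on $\Delta_y$, we conclude by Claim 1 of Lemma \ref{H2}.

\textbf{Case 3: the term is $\tau$.} Put $\tau'=\tau(x)-m$, so that $\re W(x)+s'=\omega(\tau'-3)$. On $\gamma$ we have $\tau\ge\tau'+m-CR$. For large $m$ this gives $|z|\le\frac12e^{-\tau'}$ on $\gamma$, and $|W(x')-W(x)|\le\frac14\omega(\tau'-3)$. The polydisc
$$\{|z|<e^{-\tau'},\ |W-W(x)-s'|<\tfrac12\omega(\tau'-3)\}$$
lies in $\Omega$. Both $\Theta_{s'}x$ and $\Theta_{s'}x'$ lie in the closed concentric polydisc of half the size.
\end{proof}

\begin{proof}[Proof of Theorem \ref{example}]
It remains to prove (2).

\textbf{Part 1: hyperbolicity.} For $0\le n\le h(x)$, let $x[n]$ be the first point of height $n$ on the trajectory of $x$. By Lemmas \ref{H1} and \ref{H2}, there is $C_2\ge\operatorname{diam}\{h=0\}$ such that, for $n\le h(x')$,
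\begin{equation}\label{level}
\Theta_sx=x[n],\quad d(\Theta_sx,\Theta_sx')\le C_*\quad\Longrightarrow\quad d(x[n],x'[n])\le C_2 .
\end{equation}
By Lemma \ref{H3},
\begin{equation}\label{merge}
d(x,x')\le R,\quad n\le\min(h(x),h(x'))-N(R)\quad\Longrightarrow\quad d(x[n],x'[n])\le C_2 .
\end{equation}
Let $\langle x,x'\rangle$ be the largest integer $n\le\min(h(x),h(x'))$ with $d(x[n],x'[n])\le C_2$. By \eqref{merge} and Lemma \ref{H2}, $d(x[n],x'[n])\le C$ for all $n\le\langle x,x'\rangle$. A second application of \eqref{merge} gives
\begin{equation}\label{ultra}
\langle x,x''\rangle\ge\min(\langle x,x'\rangle,\langle x',x''\rangle)-C .
\end{equation}

With $n=\langle x,x'\rangle$, let $\gamma(x,x')$ follow the flow from $x$ to $x[n]$, then a geodesic to $x'[n]$, and then the flow backwards to $x'$. If $d(x,x')\le1$, this path has bounded diameter, by \eqref{merge} and Lemma \ref{H2}.

Every point of $\gamma(x,x'')$ is at bounded distance from $x[n]$ or $x''[n]$ for some $n\ge\langle x,x''\rangle$. By symmetry consider $x[n]$. If $n\ge\langle x,x'\rangle$, it lies on $\gamma(x,x')$. Otherwise it is at bounded distance from $x'[n]$, and \eqref{ultra} gives $n\ge\min(\langle x,x'\rangle,\langle x',x''\rangle)-C$. So $x'[n]$ is at bounded distance from $\gamma(x,x')\cup\gamma(x',x'')$. By Lemma \ref{guess}, $\Omega$ is Gromov hyperbolic.

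\textbf{Part 2: the compactification.} By Lemma \ref{guess}, $(x|x')_o$ differs from the distance between $o$ and $\gamma(x,x')$ by a bounded amount. By Lemmas \ref{H1} and \ref{H2}, it therefore tends to infinity exactly when $\langle x,x'\rangle$ does. Let $x_j,x_j'$ tend to $\partial\Omega$. We show that $\langle x_j,x_j'\rangle\to\infty$ if and only if $|x_j-x_j'|\to0$.

Suppose that $|x_j-x_j'|\to0$, and fix an integer $n$. The points $x_j[n]=\Theta_{s_j}x_j$ lie in a compact subset of $\Omega$, and $|\Theta_{s_j}x_j-\Theta_{s_j}x_j'|\to0$. By \eqref{level}, $\langle x_j,x_j'\rangle\ge n$ for large $j$.

Conversely, suppose that $n_j=\langle x_j,x_j'\rangle\to\infty$. Then $x_j[n_j]$ tends to $\partial\Omega$, so the corresponding flow time tends to $0$ and $|x_j-x_j[n_j]|\to0$. The same holds for $x_j'$. The geodesic from $x_j[n_j]$ to $x'_j[n_j]$ has bounded length and tends uniformly to $\partial\Omega$. Since $\partial\Omega$ is strongly pseudoconvex off a circle, it contains no nonconstant disc. Montel's theorem and the maximum principle for $\rho$ then give $K(x,X)/|X|\to\infty$ uniformly as $x\to\partial\Omega$. So the Euclidean length of this geodesic tends to $0$.

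Thus a sequence in $\Omega$ converges in the Gromov compactification if and only if it converges in $\overline\Omega$. Both compactifications are compact and metrizable, so the identity extends to a homeomorphism.
\end{proof}

\section{Applications and examples}

We first apply Lemmas \ref{strip} and \ref{flow} in arbitrary dimension.

\begin{proof}[Proof of Theorem \ref{growth}]
Put $e(x,R)=\sup\{|y-x|:d(x,y)\le R\}$. We first show that
\begin{equation}\label{balls}
e(x,R)\le\tanh(2R)\,e(x,R+1).
\end{equation}
Let $\mathbb B$ be a Euclidean ball centered at $x$, of any radius greater than $e(x,R+1)$. A disc in $\Omega$ whose center is within distance $R$ of $x$ maps $\D_{1/2}$ into $\mathbb B$. So $K_{\mathbb B}\le2K_\Omega$ at such points. Hence $d_{\mathbb B}(x,y)\le2R$ whenever $d(x,y)\le R$, which proves \eqref{balls}.

Take a flow as in Lemma \ref{flow} with $V=\nabla\delta$ near $\partial\Omega$, and put $\xi_t=\Theta_t\xi$. By hypothesis there is $a>0$ with $d(o,\xi_t)\ge a\log(1/t)$ for small $t$. Let $C_1\ge a$ be such that trajectories have length at most $C_1\log(s''/s')$ on $[s',s'']$. Let $R$ be given by Lemma \ref{strip} for $A=2C_1/a$. Put
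$$\theta=1/\tanh(2R)>1,\qquad E(t)=\sup_{t'\le t}e(\xi_{t'},R).$$
Complex tangential discs show that $E(t)\ge c\sqrt t$.

Fix a large $S$, and call $t$ \emph{good} if $d(\xi_t,\xi_{te^S})\ge aS/2$. Let $t$ be small and good. By \eqref{balls} there are $t'\le t$ and $y\in\Omega$ with
$$d(y,\xi_{t'})\le R+1,\qquad|y-\xi_{t'}|\ge\theta E(t)-t.$$
The paths $s\mapsto\xi_s$ and $s\mapsto\Theta_sy$, for $t\le s\le te^S$, have length at most $C_1S$. By Lemma \ref{flow}, their corresponding points are at distance bounded independently of $S$ and $t$. By Lemma \ref{strip} the two paths come within distance $R$ of each other. Therefore
$$E(te^S)\ge\theta E(t)-Cte^S\ge\tfrac12(1+\theta)E(t).$$

Let $t_j=e^{-jS}$. The first $N$ distances $d(\xi_{t_j},\xi_{t_{j-1}})$ add up to at least $aNS-C$, and each is at most $C_1S$. So at least $aN/(2C_1)-C$ of $t_1,\dots,t_N$ are good. Since $E$ is bounded and nondecreasing, $E(t)\le Ct^\varepsilon$ for some $\varepsilon>0$.

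Now let $f$ be a curve through $\xi$ with $\operatorname{ord}(f-\xi)=m$ and $\rho\circ f=O(|\zeta|^N)$. For small $r$ and $t=Cr^N$, the disc $\zeta\mapsto f(r\zeta)+t\nu$ lies in $\Omega$ and is centered at $\xi_t$. Hence $cr^m\le E(t)\le Cr^{\varepsilon N}$, and so $N/m\le1/\varepsilon$. Thus $\xi$ has finite type.

For the last assertion it remains to note that a pseudoconvex domain of finite type in $\C^2$ is Gromov hyperbolic by \cite{Fia}, and satisfies the logarithmic lower bound by Catlin's estimate.
\end{proof}

We close with two examples that locate the critical flatness.

\begin{example}\label{sharp}
In the domain of Section 6, the point $x_t$ with $z=0$ and $W=\omega(t)$ has $\delta(x_t)\asymp t^{-t}$. The horizontal disc of radius $e^{-t}$ centered at $x_t$ lies in $\Omega$. Hence
$$K(x_t,(1,0))\le e^t=\exp\Bigl((1+o(1))\frac{\log(1/\delta(x_t))}{\log\log(1/\delta(x_t))}\Bigr).$$
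So the order of growth of the exponent in Theorem \ref{rate} cannot be improved.
\end{example}

\begin{example}
Let $\Omega\subset\C^2$ be a bounded $\mathcal C^2$ domain, given near $0\in\partial\Omega$ by $\re w+F(z,\im w)<0$. Suppose that $F(z,0)=O(t^{-At})$ for every $A$, where $t=\log(1/|z|)$. This covers, for instance, $F=e^{-1/|z|}$ and $F=e^{-(\log|z|)^2}$. Then $\mu(C_At^{-At})\ge e^{-t}$ for large $t$. For $A>1/\varepsilon$ this is incompatible with Proposition \ref{decay}, so $\Omega$ is not Gromov hyperbolic. By Theorem \ref{example}, the hypothesis cannot be weakened to a bound $O(t^{-At})$ for some $A>0$.
\end{example}

\end{document}
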